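\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,cite,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{defi}{Definition}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ev}{\mathbb{E}_{\mathsf v}}
\newcommand{\Ec}{\mathbb{E}_{\mathsf c}}
\newcommand{\Ee}{\mathbb{E}_{\mathsf e}}
\newcommand{\En}{\mathbb{E}_{\mathsf n}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\eloc}{e_{\mathrm{loc}}}
\newcommand{\one}{\mathbf{1}}

\title{Near-Optimal Solutions of Random Constraint Satisfaction Problems\\ via Spatial Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the search for low-energy assignments in sparse random constraint satisfaction problems (CSPs) such as $k$-SAT, graph coloring, maximum cut and maximum independent set. For several of these problems, all known efficient algorithms stop well short of the optimum. Hassani, Macris and Urbanke showed that spatial coupling leaves the optimal energy unchanged, and raised the possibility that algorithms reach it on the coupled ensemble. We prove that they do. At every arity and every clause density, a linear-time local algorithm on a long enough coupled chain attains the optimal energy per variable up to $O(w^{-1/17})$, where $w$ is the coupling width. In particular, it satisfies all but an arbitrarily small fraction of the clauses of coupled $k$-SAT throughout the satisfiable phase. The proof first bounds the energy of a decimation algorithm by an entropy gap, and then uses a potential function to show that coupling closes this gap. The potential is defined on entire labeled subtrees, so no replica symmetry or other cavity ansatz is assumed.
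\end{abstract}

\section{Introduction}

In a sparse random constraint satisfaction problem (CSP), we look for an assignment $\sigma\in\Omega^N$ that minimizes the energy
\begin{equation}
\Ham(\sigma)=\sum_a\theta_a\big(\sigma_{v(a,1)},\ldots,\sigma_{v(a,k)}\big)+\sum_{v=1}^N c(\sigma_v).
\label{eq:energy}
\end{equation}
Here $\Omega$ is a finite alphabet, and each of about $\alpha N$ clauses $a$ acts on $k$ randomly chosen variables. The function $\theta_a:\Omega^k\to\{0,1\}$ indicates that the clause is violated, and $c:\Omega\to[0,1]$ is a fixed cost. Random $k$-SAT, graph coloring, maximum cut and maximum independent set all have this form.

We keep $k$ and $\alpha$ fixed and let $N\to\infty$. There are two basic quantities: i) the minimum energy per variable, and ii) the lowest energy per variable that an efficient algorithm can find.

For the examples above, the first quantity converges to a limit $e_*(\alpha)$ \cite{BGT}. For $k$-SAT, the satisfiability threshold has been determined for large $k$ \cite{DSS}, and was recently shown to exist for all $k\ge3$ \cite{Car}. The second quantity appears to be much worse. For large $k$, formulas are satisfiable up to $\alpha\approx2^k\ln2$, but the best known polynomial-time algorithm stops at $\alpha\approx 2^k\ln k/k$ \cite{CO}. Local and low-degree algorithms provably fail a constant factor above this density \cite{BH}. On random graphs of large average degree, local algorithms find independent sets of only half the maximum size \cite{GS,RV}.

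In coding and estimation, gaps of this kind can be removed by \emph{spatial coupling}, in which copies of a system are placed along a line and each interacts with those in a window of width $w$. The technique originates with LDPC codes \cite{FZ,KRU} and was later applied to compressed sensing \cite{DJM}. Pascual Cobo, Hsieh and Venkataramanan \cite{PHV} extended it to generalized linear models. They characterize the performance of message passing on a coupled design, and then use a potential function \cite{YJNP} to show that this performance matches the optimum of the uncoupled model.

Hassani, Macris and Urbanke \cite{HMU} studied spatially coupled CSPs and proved that they have the same limiting energy $e_*(\alpha)$ as uncoupled ones. On the basis of cavity computations, they expressed the hope that \emph{algorithmic threshold saturation} occurs for well-chosen algorithms. Saturation is known for the satisfiable phase of XORSAT, which is a linear problem \cite{HMUx}, and there is numerical evidence for its optimization version \cite{AMV}. For $k$-SAT and coloring, the strongest rigorous results we know of are those of Achlioptas, Hassani, Macris and Urbanke \cite{AHMU} on unit clause propagation. For coupled $3$-SAT they reach density $3.67$, whereas the predicted threshold is $4.267$ \cite{MMZ,AV}.

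In this paper we prove that the energy reached by local algorithms on the coupled ensemble tends to $e_*(\alpha)$ as the coupling width grows. This holds for every $\alpha$ and for every CSP satisfying the usual convexity condition of the interpolation method. As in \cite{HMU}, performance is measured by the energy per variable. Thus, below the satisfiability threshold, we obtain assignments that violate at most $\epsilon N$ clauses for any prescribed $\epsilon>0$. We do not claim that they violate none.

\paragraph{Structure of the paper and main contributions.}
Section~\ref{sec:model} defines the coupled ensemble and a decimation algorithm that imitates a given random labeling of the limiting tree. Theorem~\ref{thm:generic} bounds the energy of this algorithm, for any such labeling, in terms of an entropy gap. Section~\ref{sec:main} introduces the potential function and states the main result, Theorem~\ref{thm:main}. Section~\ref{sec:examples} specializes it to standard problems. The proofs are in Section~\ref{sec:proofs}, and Section~\ref{sec:disc} lists the questions that remain.

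\paragraph{Technical Ideas.}
We follow the two-step plan of \cite{PHV}, but face two obstacles. The first is that there is no signal to decode. We take a low-temperature Gibbs sample as a fictitious signal, and have the algorithm draw each variable from the predictive law of a decoder for that signal. This use of a decoder is familiar from belief propagation guided decimation \cite{MRS} and polar source coding \cite{KU}. Its weakness is that errors may accumulate over the rounds. We prevent this by giving up a small fraction of the nodes. Their messages are chosen so that the message law on every edge is \emph{exactly} that of the decoder, and the resulting error bound does not depend on the number of rounds.

The second obstacle is that the Gibbs measure may break replica symmetry, so no tractable state evolution is available. We let messages carry everything known in a subtree, and define the potential through mutual informations between subtrees. This potential is a form of the annealed entropy, or $f$-invariant \cite{Bowen,BS,BBS}, and a first moment bound shows that it is nonnegative. We then adapt the shift argument of \cite{YJNP,KYMP}. Our version needs only the data processing inequality and the fact that a window of width $w$ changes by $1/w$ in total variation when it is shifted by one position.

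\paragraph{Notation.}
Logarithms are natural. We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy, and identify $\Z_L$ with $\{1,\ldots,L\}$. The letter $C$ denotes constants that depend only on $k$, $\alpha$ and $q=|\Omega|$.

\section{Spatially Coupled CSPs}\label{sec:model}

\subsection{Model assumptions}

Fix $k\ge2$, $\alpha>0$, the cost $c$, and a law $P_\theta$ on functions $\Omega^k\to\{0,1\}$. An \emph{uncoupled} instance has $N$ variables and a Poisson$(\alpha N)$ number of independent clauses. Each clause has a constraint $\theta\sim P_\theta$ and $k$ independent uniform variables. We make one assumption, which is checked for the standard problems in Section~\ref{sec:examples}.

\medskip\noindent\textbf{(A)} For every $\ell\ge1$, the following function of a probability vector $R$ on $\Omega^\ell$ is convex:
\[
\Gamma_\ell(R)=\E_\theta\sum_{z_1,\ldots,z_k\in\Omega^\ell}\ \prod_{i=1}^kR(z_i)\prod_{j=1}^\ell\theta(z_1^j,\ldots,z_k^j).
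\]

\subsection{Spatially Coupled Ensemble}

\begin{defi}
Let $L\ge w\ge1$. A $(w,L)$ instance has $n$ variables at each position $x\in\Z_L$, so that $N=nL$. Each position $y\in\Z_L$ has an independent Poisson$(\alpha n)$ number of independent clauses. Such a clause has a constraint $\theta\sim P_\theta$ and $k$ variables drawn independently and uniformly from those at positions $y,\ldots,y+w-1$.
\end{defi}

This is the periodic ensemble of \cite{HMU}, with Poisson clause counts. An open chain becomes a periodic one when $w-1$ positions of clauses are added. That changes energies by $O(Nw/L)$, so our main results hold for open chains too.

We view an instance as a bipartite graph whose \emph{nodes} are the variables and the clauses. The edges at a node of degree $d$ are numbered by \emph{ports} $1,\ldots,d$, in argument order at a clause and uniformly at random at a variable. An edge joining a variable at $x$ to a clause at $y$ has \emph{type} $\tau=(x,y)$ and \emph{offset} $o=x-y\in\{0,\ldots,w-1\}$. The \emph{mark} $\kappa$ of a node is its degree if it is a variable, and its constraint if it is a clause. Its \emph{local data} $\lambda$ consist of its mark, its position and the offsets at its ports.

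As $n\to\infty$, the instance converges locally in probability to a random tree. In this tree each variable has Poisson$(k\alpha)$ child clauses, and each clause has degree $k$ and an independent constraint. The port numberings, the offsets and the position of the root are independent and uniform.

In a \emph{local algorithm}, each node starts from its local data and private randomness. The nodes exchange messages for a fixed number of rounds, by a rule that does not depend on $n$, and then each variable outputs a symbol. By local convergence, the energy per variable of the output converges in probability to its expected value on the tree. We write $\eloc(w,L)$ for the infimum of these limits over all local algorithms.

At an arbitrarily small cost in energy, a local algorithm can be made to read finitely many random bits per node, and to output a fixed symbol when it meets a degree above a cutoff. It is then a finite lookup table and runs in time $O(N)$.

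\subsection{Spatially Coupled Decimation}\label{sec:alg}

\paragraph{Targets.}
A \emph{target} $P$ is a random labeling of the variables of the limiting tree, taken without positions or offsets, by elements of $\Omega$. Formally, it is a pair of laws of labeled trees, rooted at a variable and at a clause, whose expectations $\Ev$ and $\Ec$ satisfy
\begin{equation}
\Ev\sum_{i=1}^d\psi(e_i)=\alpha\,\Ec\sum_{i=1}^k\psi(e_i)=:k\alpha\,\Ee\psi .
\label{eq:unimod}
\end{equation}
Here $\psi\ge0$ is any function of an edge-rooted labeled tree, and $e_i$ is the edge at port $i$ of the root. Every local limit of labeled instances satisfies \eqref{eq:unimod}. We put $\En=\Ev+\alpha\Ec$ and note that $\En d^2\le C$. We write $X$ for the label of a root variable, and $X_1,\ldots,X_k$ for the labels next to a root clause. The energy of the target is
\[
e(P)=\Ev\,c(X)+\alpha\,\Ec\,\theta(X_1,\ldots,X_k).
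\]
Given $(w,L)$, we always add the offsets and the root position \emph{independently} of the labeled tree. This preserves \eqref{eq:unimod}.

\paragraph{The decoder.}
A \emph{schedule} consists of a set $S\subseteq\Z_L$, odd times $(t_x)_{x\in S}$ and a number of rounds $T\ge\max_xt_x$. It defines the following procedure on the labeled tree. A variable at position $x\in S$ learns its label at the start of round $t_x$. Variables speak in odd rounds and clauses in even rounds. On port $i$, a speaking node sends the number $i$, its mark, its label if already learned, and the offset and last received message of each of its other ports.

The \emph{transcript} $M$ of an edge is the sequence of its $T$ messages. The \emph{star} $\Sigma$ of a node consists of the transcripts at its ports and its label, if learned. Let $P_\lambda$ be the law of the star of the root given its local data. These are discrete objects of finite entropy, since they are functions of a ball of finite radius. Define
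\begin{align}
F&=\En H(P_\lambda)-k\alpha\,H(M\mid\tau),\label{eq:F}\\
h&=\frac1L\sum_{x\in S}H\big(X\mid\lambda,\ \text{messages received before round }t_x;\ \text{root at }x\big),\label{eq:h}
\end{align}
where $H(M\mid\tau)$ is computed under $\Ee$.

\paragraph{The algorithm.}
Now let $S=\Z_L$. Let $\pi_\tau(\cdot\mid m)$ be the law, under $\Ee$, of the next message on an edge of type $\tau$ with partial transcript $m$. Conditional laws given null events are fixed arbitrarily. Let $Q_\lambda$ be the law of the star in the following simulation of a single node. The node sends messages by the decoder's rule. Its incoming messages are drawn from $\pi_\tau$, independently across ports, each given the transcript of its own port. A variable draws its label in round $t_x$ from the conditional law under $P_\lambda$ given the messages it has received.

Fix a type $\tau$, and call one end of the edge the \emph{sender}. Under $\Ee$, given $\tau$, the sender has random local data $\lambda$ and the edge occupies a random port $i$. For a partial transcript $m=(m_1,\ldots,m_t)$, define two weights:
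\begin{itemize}
\item $p(m)$ is the product of $\pi_\tau(m_s\mid m_1,\ldots,m_{s-1})$ over the sender's rounds $s\le t$.
\item $f(m)$ is the probability, averaged over $(\lambda,i)$, that the sender emits its entries of $m$ when it is handed the other entries on port $i$ and otherwise runs as under $Q_\lambda$.
\end{itemize}
Given a parameter $\delta\in(0,1)$, call $m$ \emph{excessive} for the sender if $(1-\delta)f(m)>p(m)$.

\emph{SC-Decimation} is the following local algorithm on an unlabeled instance.
\begin{enumerate}
\item Each node starts \emph{live} with probability $1-\delta$, and \emph{dead} otherwise.
\item In its speaking rounds, a live node draws its label if this is due, as under $Q_\lambda$, and computes the decoder's messages. If one of its transcripts would become excessive for it, the node dies before sending. Otherwise it sends the messages.
\item Define $\tilde f(m)$ like $f(m)$, but with Steps 1 and 2 in force and with the requirement that the sender stay live. Then $\tilde f\le(1-\delta)f$, and $\tilde f$ vanishes on excessive transcripts, so $\tilde f\le p$. In its speaking rounds, a dead node extends the transcript $m$ at each port by a message $z$ drawn with probability proportional to $p(m,z)-\tilde f(m,z)$. If these weights all vanish, $z$ is arbitrary.
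\item After round $T$, live variables output their labels and dead variables output a fixed symbol.
\end{enumerate}

\begin{theorem}\label{thm:generic}
For every target $P$ and every schedule with $S=\Z_L$, the gap $D=h-F$ is nonnegative, and SC-Decimation yields
\[
\eloc(w,L)\le e(P)+C\,D^{1/8}.
\]
\end{theorem}

Section~\ref{sec:pf1} contains the proof. What matters is that $C$ does not depend on $P$, $w$, $L$ or the schedule.

\section{Optimal energy and the performance of SC-Decimation}\label{sec:main}

The behavior of $F$ after many rounds is described by a potential function. Removing an edge splits the labeled tree into two \emph{branches}, one at each endpoint. The branch $B$ at $u$ records marks, ports, offsets and labels, including the port of the removed edge at $u$, but no absolute positions. For $A\subseteq\Z_L$, let $B[A]$ be the branch with a label kept only if its position relative to $u$ lies in $A$. Let $\nu_A$ be the law of $B[A]$ under $\Ee$. Whether $u$ is a variable or a clause will be clear from the context.

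We call a target \emph{$K$-bounded} if, under $\Ee$, the joint law of the two branches has density at most $e^K$ with respect to the product of their laws.

\begin{defi}[Potential function]\label{def:pot}
Let $P$ be $K$-bounded and $S\subseteq\Z_L$. Write $B^x=B[S-x]$ and $\nu^x=\nu_{S-x}$. For a root with mark $\kappa$, let $B_1,\ldots,B_d$ be the branches at its neighbors. Conditionally on $\kappa$, set
\begin{align*}
g_\kappa(x_1,\ldots,x_d)&=\KL\big(\Law(B_1^{x_1},\ldots,B_d^{x_d})\,\big\|\,\nu^{x_1}\otimes\cdots\otimes\nu^{x_d}\big),\\
g^+_\kappa(x_1,\ldots,x_d)&=g_\kappa(x_1,\ldots,x_d)-H(X\mid B_1^{x_1},\ldots,B_d^{x_d}),
\end{align*}
the second for variables only. With independent uniform offsets $o,o_1,o_2,\ldots$, let
\[
G_{\mathsf v}(x)=\begin{cases}\Ev\,g^+_\kappa(x-o_1,\ldots,x-o_d),&x\in S,\\ \Ev\,g_\kappa(x-o_1,\ldots,x-o_d),&x\notin S,\end{cases}
\qquad G_{\mathsf c}(y)=\Ec\,g_\kappa(y+o_1,\ldots,y+o_k).
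\]
Let $J(x,y)=I(B_{\mathsf v}^x;B_{\mathsf c}^y)$, where $B_{\mathsf v}$ and $B_{\mathsf c}$ are the branches at the variable and at the clause of the root edge. The potential is
\begin{equation}
\Phi(S)=\frac1L\sum_{x\in\Z_L}\Big[k\alpha\,\E_oJ(x+o,x)-G_{\mathsf v}(x)-\alpha\,G_{\mathsf c}(x)\Big].
\label{eq:pot}
\end{equation}
\end{defi}

All terms are finite. Indeed, by \eqref{eq:unimod} and $K$-boundedness, the law of $B_i$ given the rest of the tree has density at most $e^K$ with respect to $\nu_{\Z_L}$. Hence $0\le J\le K$, and $0\le g_\kappa\le Kd$ by the chain rule. The value $\Phi_*=\Phi(\Z_L)$ does not depend on $L$.

Our benchmark is the following known result.

\begin{theorem}[Optimal energy \cite{BGT,HMU}]\label{thm:static}
Assume \textbf{(A)}. In the uncoupled ensemble, $\frac1N\min\Ham$ converges in probability to a constant $e_*(\alpha)$. For each fixed $(w,L)$, it converges to the same constant in the coupled ensemble as $n\to\infty$.
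\end{theorem}

The cited papers treat specific models. Appendix~\ref{app:interp} repeats their argument under \textbf{(A)}, because we need a by-product of it. We can now state the main result.

\begin{theorem}\label{thm:main}
Assume \textbf{(A)}. For every $\alpha>0$ and $w\ge1$,
\begin{equation}
e_*(\alpha)\le\liminf_{L\to\infty}\eloc(w,L)\le\limsup_{L\to\infty}\eloc(w,L)\le e_*(\alpha)+C\,w^{-1/17}.
\label{eq:main}
\end{equation}
\end{theorem}

The proof occupies Sections~\ref{sec:pf3} and~\ref{sec:target}. The upper bound comes from SC-Decimation with the positions assigned in the order $1,2,\ldots,L$.

\begin{corr}[Algorithmic threshold saturation]\label{cor:sat}
Assume \textbf{(A)} and let $\epsilon>0$. For all sufficiently large $w$, and all $L$ sufficiently large given $w$, there is a local algorithm with running time $O(N)$ whose output $\hat\sigma$ on a $(w,L)$ instance satisfies
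\[
\Ham(\hat\sigma)\le\min_\sigma\Ham(\sigma)+\epsilon N
\]
with probability tending to one as $n\to\infty$.
\end{corr}
\begin{proof}
By Theorem~\ref{thm:main}, $\eloc(w,L)<e_*(\alpha)+\epsilon/2$ for such $w$ and $L$. Choose a finite table whose limiting energy is below this bound, and apply Theorem~\ref{thm:static}.
\end{proof}

The table need not be known in advance. One can list all finite tables, run as many as fit in time $N\log N$, and keep the best output. Every fixed table is tried once $n$ is large, so this single algorithm also has the guarantee of Corollary~\ref{cor:sat}.

\section{Examples}\label{sec:examples}

In each row below, $\Gamma_\ell$ is a sum of convex functions of linear forms in $R$, so \textbf{(A)} holds. The sign patterns $s$ are uniform, and a bar denotes the bitwise complement.
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{lll}
Problem & $\theta(z)$ & $\Gamma_\ell(R)$\\ \hline
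$k$-SAT & $\one\{z=s\}$ & $2^{-k}\big(R(0^\ell)+R(1^\ell)\big)^k$\\
$k$-NAE-SAT & $\one\{z\in\{s,\bar s\}\}$ & $2^{-k}\sum_{\xi}\big(R(\xi)+R(\bar\xi)\big)^k$\\
$q$-coloring, Max-Cut & $\one\{z_1=z_2\}$ & $\sum_\xi R(\xi)^2$\\
Independent set & $z_1z_2$ & $R(1^\ell)^2$
\end{tabular}
\end{center}

\paragraph{Satisfiability and coloring.}
Take $c=0$. As in \cite{HMU}, define the threshold $\alpha_s=\sup\{\alpha:e_*(\alpha)=0\}$. Any density at which uncoupled instances are satisfiable with non-vanishing probability is at most $\alpha_s$. For every $\alpha<\alpha_s$, Corollary~\ref{cor:sat} gives an assignment violating at most $\epsilon N$ clauses, and for $\alpha>\alpha_s$ no such assignment exists once $\epsilon$ is small. This applies to $3$-SAT and $3$-coloring as well as to large $k$ and $q$. Hence the proposal of \cite{HMU,AHMU}, to bound $\alpha_s$ from below by analyzing algorithms on coupled instances, loses nothing in the limit of wide coupling.

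\paragraph{Cuts and independent sets.}
For $k=2$, an instance is a graph of average degree $2\alpha$. Coloring with $q=2$ gives a cut within $\epsilon N$ edges of the maximum. For independent sets, take $\Omega=\{0,1\}$ and $c(z)=1-z$. Deleting one endpoint of each violated edge from $\{v:\sigma_v=1\}$ leaves an independent set of size at least $N-\Ham(\sigma)$, and $N-\min\Ham$ is the independence number. So on coupled graphs of any average degree, a local algorithm finds an independent set within $\epsilon N$ vertices of the maximum. The factor of two in \cite{RV} disappears, although the independence ratio is the same as without coupling.

\section{Proofs of main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:generic}}\label{sec:pf1}

\paragraph{The gap is a relative entropy.}
For a star $\Sigma$ produced by the decoder, $-\log Q_\lambda(\Sigma)$ is the sum of $-\log\pi_\tau$ over all incoming messages, plus one term for the label. Every message on an edge is incoming at exactly one endpoint. By \eqref{eq:unimod} and the chain rule, the message terms therefore have $\En$-mean $k\alpha H(M\mid\tau)$. The label term has mean $h$. Hence
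\[
\En\,\KL(P_\lambda\|Q_\lambda)=k\alpha H(M\mid\tau)+h-\En H(P_\lambda)=D,
\]
and $D\ge0$. Let $\varepsilon_\lambda$ be the total variation distance between $P_\lambda$ and $Q_\lambda$. The Pinsker and Cauchy--Schwarz inequalities give
\begin{equation}
\En[(1+d)\,\varepsilon_\lambda]\le C\sqrt D.
\label{eq:pinsker}
\end{equation}

\paragraph{Excessive transcripts are rare.}
Fix $\tau$ and a sender, and let $p'(m)$ be the product of the $\pi_\tau$ over the rounds of the other endpoint. Averaged over $(\lambda,i)$, the transcript at port $i$ starts with $m$ with probability $P_\tau(m)=p(m)p'(m)$ under $P_\lambda$, and with probability $Q_\tau(m)=f(m)p'(m)$ under $Q_\lambda$. Let $\mathcal A$ be the event that some prefix is excessive for the sender. Summing over the minimal excessive prefixes gives $P_\tau(\mathcal A)\le(1-\delta)Q_\tau(\mathcal A)$. Therefore
\begin{equation}
\delta\,Q_\tau(\mathcal A)\le Q_\tau(\mathcal A)-P_\tau(\mathcal A)\le\Ee[\varepsilon_\lambda\mid\tau].
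\label{eq:rare}
\end{equation}

\paragraph{The message laws are exact.}
\begin{lemma}\label{lem:exact}
Run SC-Decimation on the random unlabeled branch at the sender of an edge of type $\tau$, and hand the sender the other endpoint's entries of $m$. Then it emits its own entries of $m$ with probability $p(m)$.
\end{lemma}
\begin{proof}
We use induction on the length $t$ of the transcript, for all types and both choices of sender together. There is nothing to prove if $t=0$ or if round $t$ belongs to the other endpoint. Otherwise, write the transcript as $(m,z)$ with $m$ of length $t-1$.

Given the sender's $(\lambda,i)$, the unlabeled branches at its other neighbors are independent, and each has the law considered in the lemma. Prescribe transcripts of length $t-1$ on these ports. They occur exactly when each participant emits its own entries upon being handed those of the others. These events depend on disjoint sources of randomness. By induction, each neighbor contributes its weight $p$, just as if its messages were drawn from $\pi_\tau$. This is the experiment that defines $\tilde f$. So the sender emits $(m,z)$ and stays live with probability $\tilde f(m,z)$.

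Also by induction, it emits $m$ with probability $p(m)=\sum_{z'}p(m,z')$. Thus it emits $m$ and is dead when it sends in round $t$ with probability $\sum_{z'}[p(m,z')-\tilde f(m,z')]$. Step 3 assigns the part $p(m,z)-\tilde f(m,z)$ of this probability to $z$. The two contributions add up to $p(m,z)$.
\end{proof}

\paragraph{The energy.}
Apply Lemma~\ref{lem:exact} and the same factorization to all neighbors of the root. Given $\lambda$, the root stays live and has star $\Sigma$ with probability $(1-\delta)Q_\lambda(\Sigma)$ if no transcript in $\Sigma$ has a prefix excessive for the root, and with probability zero otherwise. A union bound over the ports, together with \eqref{eq:unimod}, \eqref{eq:rare} and \eqref{eq:pinsker}, gives
\begin{equation}
\En\one\{\text{root ends dead}\}\le(1+\alpha)\delta+\delta^{-1}\En[d\,\varepsilon_\lambda]\le C\big(\delta+\sqrt D/\delta\big).
\label{eq:dead}
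\end{equation}

Give each star a nominal cost in $[0,1]$. At a variable, this is $c$ evaluated at its label. At a clause, it is $\theta$ evaluated at the labels announced by the neighbors, or $1$ if these are not well defined. Under $P_\lambda$, the nominal cost has $\En$-mean $e(P)$. In the algorithm, the nominal costs of live nodes therefore contribute at most $e(P)+\En\varepsilon_\lambda$. The true cost of a node equals its nominal cost unless the node or a neighboring variable is dead. By \eqref{eq:unimod}, the limiting energy is thus at most
\[
e(P)+\En\varepsilon_\lambda+\En\big[(1+d)\one\{\text{root ends dead}\}\big]\le e(P)+C\sqrt D+C\big(\delta+\sqrt D/\delta\big)^{1/2},
\]
where we used \eqref{eq:dead} and Cauchy--Schwarz. If $0<D<1$, take $\delta=D^{1/4}$. If $D=0$, let $\delta\to0$. If $D\ge1$, the theorem holds because $\eloc\le1+\alpha$. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:pf3}

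\subsubsection{From transcripts to the potential}

\begin{lemma}\label{lem:limit}
Let $P$ be $K$-bounded, and fix $S$ and $(t_x)_{x\in S}$. Then $F\to\Phi(S)$ as $T\to\infty$.
\end{lemma}
\begin{proof}
Let $Y_i$ be the sequence of messages that the root receives at port $i$, from a neighbor at position $x_i$. Given $x_i$, it is a function of $B_i^{x_i}$, and as $T\to\infty$ the $\sigma$-field it generates increases to that of $B_i^{x_i}$. Let $\tilde\nu^{x_i}$ be the image of $\nu^{x_i}$ under this function, and put $Y=(Y_1,\ldots,Y_d)$. The outgoing messages are determined by $\lambda$, $Y$ and the learned label. So, conditionally on $\lambda$,
\[
H(P_\lambda)=\sum_i\E[-\log\tilde\nu^{x_i}(Y_i)]-\KL\Big(\Law(Y)\,\Big\|\bigotimes_i\tilde\nu^{x_i}\Big)+H(X\mid Y)\,\one\{\text{label learned}\}.
\]
Let $Y^\to$ and $Y^\gets$ be the messages sent in the two directions of an edge. By \eqref{eq:unimod}, the first sum has $\En$-mean
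\[
k\alpha\big[H(Y^\to\mid\tau)+H(Y^\gets\mid\tau)\big]=k\alpha\big[H(M\mid\tau)+I(Y^\to;Y^\gets\mid\tau)\big].
\]
Thus $F$ is the expression \eqref{eq:pot} with every branch replaced by its messages. Relative entropies and conditional entropies converge along increasing $\sigma$-fields. All terms are bounded by $K(d+1)+\log q$, so dominated convergence completes the proof.
\end{proof}

\subsubsection{Threshold saturation}

For $1\le j\le L$, let $h_j$ be the entropy of the root label $X$ given the whole unlabeled tree, its offsets, and the labels at relative positions $-1,\ldots,-(j-1)$ modulo $L$. Then $\log q\ge h_1\ge\cdots\ge h_L\ge0$. Put $\bar h=\frac1L\sum_jh_j$.

\begin{prop}\label{prop:sat}
Fix $w$. Let $P$ be a $K$-bounded target such that $\Phi(S)\ge0$ for all $L\ge w$ and all $S\subseteq\Z_L$. Then, for $0<\eta<1/2$,
\[
\limsup_{L\to\infty}\bar h\le\Phi_*+4\eta\log q+\frac{CK}{\eta w}.
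\]
\end{prop}

\begin{proof}
We take $S=\{1,\ldots,j\}$ with $j$ of order $\eta L$. We will show that the local density of $\Phi(S)$ is nearly constant, except for a drop of $h_{j+1}$ at the end of $S$. The density is close to $\Phi_*$ inside $S$, so $\Phi(S)\ge0$ limits the size of the drop.

\emph{Step 1: A profile of bounded variation.}
Condition on the mark $\kappa$ of the root, and fix a port $i$. For a function $W$ of the labeled tree outside $B_i$, let
\[
\iota(A;W)=\E\,\KL\big(\Law(B_i[A]\mid W)\,\big\|\,\nu_A\big).
\]
Let $\bar\iota(A)\in[0,K]$ be its value when $W$ is everything outside $B_i$. For $A\subseteq A'$, the chain rule identifies $\iota(A';W)-\iota(A;W)$ with the mean relative entropy of $\Law(B_i[A']\mid B_i[A],W)$ with respect to $\nu_{A'}(\cdot\mid B_i[A])$. By convexity, this can only grow when $W$ is refined. Hence
\begin{equation}
0\le\iota(A';W)-\iota(A;W)\le\bar\iota(A')-\bar\iota(A).
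\label{eq:dpi}
\end{equation}
Write $S_j=\{1,\ldots,j\}$. For $1\le j<L$, the union of $S_j-x$ and $S_j-x-1$ is $S_{j+1}-x-1$. So \eqref{eq:dpi} gives, for every $W$,
\begin{equation}
\big|\iota(S_j-x-1;W)-\iota(S_j-x;W)\big|\le\Delta_{\kappa,i}(x),
\label{eq:Delta}
\end{equation}
where $\Delta_{\kappa,i}(x)=2\bar\iota(S_{j+1}-x-1)-\bar\iota(S_j-x)-\bar\iota(S_j-x-1)$. Define
\[
V_j=\En\Big[d\sum_{i=1}^d\sum_{x\in\Z_L}\Delta_{\kappa,i}(x)\Big].
\]
The sum over $x$ equals $2\sum_x[\bar\iota(S_{j+1}-x)-\bar\iota(S_j-x)]$, which telescopes in $j$. Thus $\sum_{j<L}V_j\le2KL\,\En d^2$. For large $L$, we can therefore choose $j\in[\eta L,2\eta L]$ with
\begin{equation}
V_j\le CK/\eta.
\label{eq:Vj}
\end{equation}
Fix this $j$, and let $S=S_j$ in Definition~\ref{def:pot}.

\emph{Step 2: Shifting by one position.}
By the chain rule, $g_\kappa(x_1,\ldots,x_d)$ equals $\iota(S-x_i;W)$ plus a term that does not depend on $x_i$, where $W=(B_l^{x_l})_{l\ne i}$. The same holds for $g_\kappa^+$, with $X$ added to $W$.

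Suppose that the root is a variable, that $x_l=x-o_l$ for $l\ne i$, and that $W$ contains $X$ exactly when $x\in S$. Then $\kappa$, $i$, $(o_l)_{l\ne i}$ and $W$ together form the branch $B_{\mathsf v}^x$ of the edge $e_i$. Similarly, at a clause with $x_l=y+o_l$ for $l\neq i$, they form $B_{\mathsf c}^y$. With these choices, \eqref{eq:unimod} gives, for all $x$ and $y$,
\begin{equation}
\Ev\sum_i\iota(S-y;W)=k\alpha J(x,y)=\alpha\,\Ec\sum_i\iota(S-x;W).
\label{eq:J}
\end{equation}

Let $1\le x<L$. To pass from $G_{\mathsf v}(x)$ to $G_{\mathsf v}(x+1)$, we first increase the $d$ arguments one at a time, keeping the choice between $g^+$ and $g$ made at $x$. The $i$th increment is
\[
\iota(S-x-1+o_i;W)-\iota(S-x+o_i;W),
\]
where the branches $l<i$ in $W$ have already been shifted. By \eqref{eq:Delta}, its absolute value is at most $\Delta_{\kappa,i}(x-o_i)$, whatever the other arguments are. The laws of $o_l$ and $o_l-1$ are within total variation distance $1/w$, and the offsets are independent of each other and of the branches. Undoing the shifts of the branches $l<i$ therefore changes the mean increment by at most $(2d/w)\,\E_{o}\Delta_{\kappa,i}(x-o)$. After this change, \eqref{eq:J} shows that the increments sum to
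\[
k\alpha\,\E_o\big[J(x,x+1-o)-J(x,x-o)\big]=\frac{k\alpha}w\big[J(x,x+1)-J(x,x-w+1)\big].
\]
If $x=j$, we must finally replace $g^+$ by $g$ at position $j+1$, which adds exactly $h_{j+1}$. Hence
\begin{equation}
G_{\mathsf v}(x+1)-G_{\mathsf v}(x)=\frac{k\alpha}w\big[J(x,x+1)-J(x,x-w+1)\big]+h_{j+1}\one\{x=j\}+r_{\mathsf v}(x).
\label{eq:shiftv}
\end{equation}
For clauses we argue in the same way, but compare each increment with the one in which all other branches \emph{have} been shifted. This gives
\begin{equation}
\alpha\big[G_{\mathsf c}(x+1)-G_{\mathsf c}(x)\big]=\frac{k\alpha}w\big[J(x+w,x+1)-J(x,x+1)\big]+r_{\mathsf c}(x).
\label{eq:shiftc}
\end{equation}
By the definition of $V_j$, the remainders satisfy $\sum_x\big(|r_{\mathsf v}(x)|+|r_{\mathsf c}(x)|\big)\le2V_j/w$.

\emph{Step 3: A conserved quantity.}
Define
\[
U(x)=\frac{k\alpha}w\sum_{l=0}^{w-1}J(x+l,\,x+l-w+1)-G_{\mathsf v}(x)-\alpha G_{\mathsf c}(x).
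\]
When $x$ increases by one, the first term changes by $\frac{k\alpha}w[J(x+w,x+1)-J(x,x-w+1)]$. This is the sum of the terms involving $J$ in \eqref{eq:shiftv} and \eqref{eq:shiftc}. Therefore
\[
U(x+1)-U(x)=-h_{j+1}\one\{x=j\}-r_{\mathsf v}(x)-r_{\mathsf c}(x).
\]
With $x_0=\lceil j/2\rceil$, it follows that
\begin{equation}
U(x)\le U(x_0)-h_{j+1}\one\{x>j\}+2V_j/w,\qquad1\le x\le L.
\label{eq:conserve}
\end{equation}

We now compare $U$ with the potential. We have
\[
\frac1L\sum_xU(x)-\Phi(S)=\frac{k\alpha}L\sum_y\E_o\big[J(y+w-1,y)-J(y+o,y)\big].
\]
By \eqref{eq:Delta} and \eqref{eq:J}, $k|J(x+1,y)-J(x,y)|\le\Ec\sum_i\Delta_{\kappa,i}(x)$. So the right side is at most $wV_j/L$ in absolute value, which tends to zero as $L\to\infty$.

Moreover, every branch that enters $U(x_0)$ shows all its labels up to depth $j/(2w)-3$, and this depth tends to infinity. Each relative entropy and conditional entropy in $U(x_0)$ lies between its value for fully labeled branches cut at that depth and its value for whole fully labeled branches. Hence $U(x_0)\to\Phi_*$.

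Averaging \eqref{eq:conserve} over $x$ and using \eqref{eq:Vj}, we obtain
\[
0\le\Phi(S)\le\Phi_*-(1-2\eta)h_{j+1}+\frac{CK}{\eta w}+o(1).
\]
Since $\bar h\le2\eta\log q+h_{j+1}\le4\eta\log q+(1-2\eta)h_{j+1}$, the proposition follows.
\end{proof}

\subsubsection{Completing the proof}

The next proposition, proved in Section~\ref{sec:target}, supplies a target to which Proposition~\ref{prop:sat} applies.

\begin{prop}\label{prop:target}
Assume \textbf{(A)}. For every $w\ge1$ and $\beta>0$, there is a $3\beta$-bounded target $P$ such that $e(P)\le e_*(\alpha)+\beta^{-1}\log q$, and $\Phi(S)\ge0$ for all $L\ge w$ and all $S\subseteq\Z_L$.
\end{prop}

Take this target, and use the schedule $S=\Z_L$, $t_j=2jr+1$. Before round $t_j$, a variable at position $j$ has learned the tree and its offsets up to distance $2r$. It has also learned the labels at positions $1,\ldots,j-1$ within that distance. So $\limsup_{r\to\infty}h\le\bar h$. Letting $T\to\infty$ and then $r\to\infty$, Theorem~\ref{thm:generic} and Lemma~\ref{lem:limit} give $\bar h\ge\Phi_*$ and
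\[
\eloc(w,L)\le e(P)+C(\bar h-\Phi_*)^{1/8}.
\]
Choose $\beta=w^{1/17}$, and apply Proposition~\ref{prop:sat} with $K=3\beta$ and $\eta=\frac14\sqrt{\beta/w}$. Then
\[
\limsup_{L\to\infty}\eloc(w,L)\le e_*(\alpha)+\frac{\log q}\beta+C\Big(\frac\beta w\Big)^{1/16}\le e_*(\alpha)+Cw^{-1/17}.
\]
The lower bound in \eqref{eq:main} follows from Theorem~\ref{thm:static}. \qed

\subsection{Proof of Proposition \ref{prop:target}}\label{sec:target}

The target will be a local limit of Gibbs samples on coupled instances. We fix $L$ in Steps 1--3 and remove the dependence on it in Step 4.

The Gibbs measure of an instance is proportional to $e^{-\beta\Ham}$. Let $\langle\cdot\rangle$ denote the average over independent samples $\sigma^1,\sigma^2,\ldots$ from it. For a given $\ell$, let $R_x$ be the empirical distribution of $(\sigma_v^1,\ldots,\sigma_v^\ell)$ over the variables at position $x$, and let $\bar R=\frac1L\sum_xR_x$. The following lemma is proved in Appendix~\ref{app:interp}.

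\begin{lemma}\label{lem:flat}
One can add to the $(w,L)$ instance an independent Poisson process of auxiliary two-variable clauses, of expected size $o(N)$, so that $\E\langle\|R_x-\bar R\|_2^2\rangle\to0$ for all $x$ and $\ell$ as $n\to\infty$.
\end{lemma}

Draw $\sigma$ from the Gibbs measure of this enlarged instance, and then delete the auxiliary clauses. The mean energy of a Gibbs measure exceeds the minimum energy by at most $\beta^{-1}N\log q$. So Theorem~\ref{thm:static} gives
\begin{equation}
\limsup_{n\to\infty}\frac1N\E\,\Ham(\sigma)\le e_*(\alpha)+\beta^{-1}\log q.
\label{eq:gibbs}
\end{equation}
Let $\hat P_n$ be the empirical law of the labeled instance, with positions, as seen from a uniform variable. Its unlabeled marginal converges and $\Omega$ is finite. Hence, along a subsequence, $\hat P_n$ converges in distribution to a random law $\hat P$.

We will use the Mecke formula \cite[Chapter 4]{LP}: for a Poisson process $\Pi$ with intensity $\Lambda$ and any $\psi\ge0$,
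\[
\E\sum_{a_1,\ldots,a_s\in\Pi\ \text{distinct}}\psi(a_1,\ldots,a_s;\Pi)=\int\E\,\psi\Big(a_1,\ldots,a_s;\Pi+\sum_i\delta_{a_i}\Big)\,\Lambda^{\otimes s}(da).
\]

\paragraph{Step 1: Under $\hat P$, the labeled tree is independent of the positions.}
Fix a possible ball $\mathsf t$ of even radius around the root variable of the tree, and a labeling $\xi$ of it. Call the variables at distance equal to the radius \emph{boundary} variables, and the others \emph{interior}. A \emph{placement} $\mathsf p$ specifies the root position and the offsets in $\mathsf t$. Let $N_{\mathsf p}$ be the fraction of variables whose ball is $(\mathsf t,\xi,\mathsf p)$.

In computing $\E[N_{\mathsf p}N_{\mathsf p'}]$, we may neglect pairs of balls that intersect or meet an auxiliary clause. The Mecke formula, applied to the clauses of the two balls, then gives
\[
\E[N_{\mathsf p}N_{\mathsf p'}]=c_{\mathsf t}\,\E[\one_{\mathcal I}\,\Psi(\mu)]+o(1).
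\]
On the right, the variables of two copies of $\mathsf t$ are chosen independently and uniformly at the positions prescribed by $\mathsf p$ and $\mathsf p'$. The event $\mathcal I$ says that the interior variables are isolated in the enlarged instance, and $\mu$ is the Gibbs marginal of that instance on the boundary variables. The quantity $\Psi(\mu)$ is the Gibbs probability of the labels $(\xi,\xi)$ after the clauses of the two copies have been inserted:
\[
\Psi(\mu)=\frac{b(\xi,\xi)\,\mu(\xi_\partial,\xi_\partial)}{\sum_{\xi',\xi''}b(\xi',\xi'')\,\mu(\xi'_\partial,\xi''_\partial)}.
\]
Here $\partial$ denotes restriction to the boundary, and $b>0$ is the Boltzmann weight of the inserted clauses and the interior costs. Neither $c_{\mathsf t}$ nor the continuous function $\Psi$ depends on the placements.

Given the instance, $\mathcal I$ is independent of $\mu$. Its conditional probability converges in probability to a constant that does not depend on the placements, since the fraction of isolated variables at each position tends to $e^{-k\alpha}$. Now approximate $\Psi$ uniformly by polynomials. A monomial of degree $\ell$ in the entries of $\mu$ has expectation $\E\langle\prod_vR_{x(v)}(z_v)\rangle$, where $v$ runs over the boundary variables, $x(v)$ is the position of $v$, and $z_v\in\Omega^\ell$. By Lemma~\ref{lem:flat}, each $R_{x(v)}$ can be replaced by $\bar R$ with error $o(1)$.

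So $\E[N_{\mathsf p}N_{\mathsf p'}]$ is the same for all pairs of placements, up to $o(1)$. Hence $\E(N_{\mathsf p}-N_{\mathsf p'})^2\to0$. Almost surely, then, all placements of every labeled ball are equally likely under $\hat P$. That is, $\hat P$ is a target with independent uniform offsets and root position.

\paragraph{Step 2: $\hat P$ is almost surely $3\beta$-bounded.}
Let $\psi\ge0$ be a bounded function of a constraint and $k$ labeled rooted balls without positions. For a clause $a$, evaluate $\psi$ at $\theta_a$ and at the balls around its variables in the instance with $a$ removed. Let $\chi\ge0$ be a bounded continuous function of finitely many ball frequencies. Apply the Mecke formula to $\E[\chi(\hat P_n)\frac1{\alpha N}\sum_a\psi(a)]$.

Inserting one clause multiplies the Gibbs measure by a density in $[e^{-\beta},e^\beta]$. For a fixed labeling, it changes the ball frequencies by $o(1)$ in probability. The variables of the inserted clause are independent and uniform in a window, and by Step 1 all windows have the same limiting statistics. Passing to the limit, we get
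\[
e^{-\beta}\,\E\big[\chi(\hat P)\,(P_\theta\otimes\hat P^{\otimes k})(\psi)\big]\le\E\big[\chi(\hat P)\,\hat\E_{\mathsf c}\psi\big]\le e^{\beta}\,\E\big[\chi(\hat P)\,(P_\theta\otimes\hat P^{\otimes k})(\psi)\big],
\]
where $\hat\E_{\mathsf c}$ is the clause-rooted expectation of $\hat P$. Since $\chi$ and $\psi$ are arbitrary, the clause-rooted law is almost surely within a factor $e^{\pm\beta}$ of $P_\theta\otimes\hat P^{\otimes k}$. The ports occupied by the root's edges at its variables are conditionally independent and uniform. So the joint law of the two branches of an edge is within a factor $e^{\pm\beta}$ of a product law. Its marginals are then within $e^{\pm\beta}$ of the two factors, which gives the density bound $e^{3\beta}$.

By \eqref{eq:gibbs} and Fatou's lemma, we can now choose a point $P$ in the support of the law of $\hat P$ that has the properties in Steps 1 and 2 and satisfies $e(P)\le e_*(\alpha)+\beta^{-1}\log q$. Along our subsequence, every neighborhood of $P$ contains $\hat P_n$ with probability bounded away from zero.

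\paragraph{Step 3: A first moment bound.}
This step adapts the star--edge inequality of \cite{BS} to the coupled ensemble. Fix a schedule. Let $\bar M$ be a function of the transcript with values in a finite set $\mathcal Y$, and let $\bar P_\lambda$ be the law, given $\lambda$, of its $d$ values at the ports of the root. We claim that
\begin{equation}
\En H(\bar P_\lambda)\ge k\alpha\,H(\bar M\mid\tau).
\label{eq:staredge}
\end{equation}

Let $\tilde P_\lambda=(1-\epsilon)\bar P_\lambda+\epsilon\,\mathrm{Unif}(\mathcal Y^d)$. Condition on the local data of all nodes of the $(w,L)$ instance. For each type, the variable ports and the clause ports are then joined by an independent uniform matching. Consider an assignment $y$ of symbols in $\mathcal Y$ to all ports, and call it \emph{consistent} if the two ends of every edge agree. This requires equal histograms on the two sides of each type. In that case it has probability $1/\mathcal N(y)$, where $\mathcal N(y)$ is the product over the types of the multinomial coefficients of these histograms. Therefore
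\[
\E\sum_{y\text{ consistent}}\mathcal N(y)\prod_u\tilde P_{\lambda_u}(y_u)\le\sum_y\prod_u\tilde P_{\lambda_u}(y_u)=1,
\]
where $y_u$ lists the symbols at node $u$. By Markov's inequality, with probability at least $1-1/N$, every consistent $y$ satisfies
\begin{equation}
\frac1N\log\mathcal N(y)\le-\frac1N\sum_u\log\tilde P_{\lambda_u}(y_u)+\frac{\log N}N.
\label{eq:markov}
\end{equation}

Run the decoder on the finite instance labeled by $\sigma$, and let $y$ record the values of $\bar M$. With probability bounded away from zero, \eqref{eq:markov} holds and $\hat P_n$ lies in any prescribed neighborhood of $P$. As $n\to\infty$ and the neighborhood shrinks, the left side tends to $k\alpha H(\bar M\mid\tau)$ by Stirling's formula. The right side tends to $\En[-\log\tilde P_\lambda]$. Here nodes of large degree are negligible, because $-\log\tilde P_\lambda\le\log(1/\epsilon)+d\log|\mathcal Y|$ and the degrees are uniformly integrable. Finally,
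\[
\En[-\log\tilde P_\lambda]\le\En H(\bar P_\lambda)-(1+\alpha)\log(1-\epsilon).
\]
Letting $\epsilon\to0$ proves \eqref{eq:staredge}.

\paragraph{Step 4: One target for all $L$.}
Let $P^{(s)}$ be the target obtained above for $L=s!$. Targets form a compact set under weak convergence, so this sequence has a limit point $P$. The energy bound and $3\beta$-boundedness pass to the limit.

Fix $L\ge w$ and a schedule on $\Z_L$. When $L$ divides $s!$, extend the schedule periodically to $\Z_{s!}$. Messages contain no absolute positions, so this extension changes neither side of \eqref{eq:staredge}. Thus \eqref{eq:staredge} holds on $\Z_L$ for $P^{(s)}$ when $s$ is large. Both sides are continuous in the target, because the law of $\lambda$ is fixed and $H(\bar P_\lambda)\le d\log|\mathcal Y|$. Hence \eqref{eq:staredge} holds for $P$.

Now use $H(\bar P_\lambda)\le H(P_\lambda)$ and refine $\bar M$ towards $M$. This gives $F\ge0$ for every schedule. Lemma~\ref{lem:limit} then yields $\Phi(S)\ge0$. \qed

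\section{Discussion and future directions}\label{sec:disc}

We have shown that spatial coupling lets a local algorithm approach the optimal energy of any sparse random CSP satisfying \textbf{(A)}, at every density. The algorithm relies on the positions of the nodes, and gives no method for solving uncoupled instances.

The main remaining question concerns exact solutions. For fixed $w$, our bound on the fraction of violated clauses is small but positive, since dead nodes do not respect their constraints. We do not know whether, for $\alpha<\alpha_s$ and some finite $w$, an efficient algorithm can satisfy every clause.

The exponent $1/17$ has not been optimized. The length $L$ and the number of rounds come from compactness arguments, and we have no explicit bounds on them. It would be useful to replace the subtree messages by short summaries, such as those of survey propagation, without losing the guarantee.

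Finally, Theorem~\ref{thm:generic} and Proposition~\ref{prop:sat} do not use \textbf{(A)}. Convexity enters only through the interpolation in Appendix~\ref{app:interp}. An extension to other CSPs therefore needs only a substitute for Theorem~\ref{thm:static} and Lemma~\ref{lem:flat}.

\appendix

\section{Interpolation and proofs of Theorem \ref{thm:static} and Lemma \ref{lem:flat}}\label{app:interp}

We use the interpolation method of \cite{GT,FL,BGT}, applied to coupled instances as in \cite{HMU}. Let $Z=\sum_\sigma e^{-\beta\Ham(\sigma)}$ and $\zeta=1-e^{-\beta}$. For a probability vector $\rho$ on the variables, a \emph{$\rho$-clause} draws its variables independently from $\rho$. Let $R_\rho$ be the law of $(\sigma^1_v,\ldots,\sigma_v^\ell)$ for $v\sim\rho$.

Suppose that an instance contains a Poisson number of $\rho$-clauses, independent of its other clauses. The derivative of $\E\log Z$ with respect to their mean number is
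\begin{equation}
\E\log\big(1-\zeta\langle\theta\rangle\big)=-\sum_{\ell\ge1}\frac{\zeta^\ell}\ell\,\E\langle\Gamma_\ell(R_\rho)\rangle,
\label{eq:deriv}
\end{equation}
where $\theta$ is evaluated on a fresh $\rho$-clause. Let $\rho=\sum_is_i\rho_i$ be a convex combination. To \emph{split} the $\rho$-clauses means to replace them by $\rho_i$-clauses, with mean numbers in the proportions $s_i$. Since $R_\rho$ is linear in $\rho$, \eqref{eq:deriv} and \textbf{(A)} show that splitting cannot increase $\E\log Z$. The same holds for \emph{auxiliary} clauses, which have two variables and the constraint $\one\{z_1=z_2\}$. For these, $\Gamma_\ell(R)=\|R\|_2^2$.

Let $\phi_N(\gamma)$ be $\E\log Z$ for the uncoupled instance with an additional Poisson$(\gamma N)$ uniform auxiliary clauses. Splitting the variables into two groups shows that $\phi_N(\gamma)$ is superadditive in $N$. It is also at most $N\log q$, so $\phi_N(\gamma)/N$ has a finite limit.

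Now take the $(w,L)$ instance and $s\in[0,1]$. Add Poisson$((1-s)\gamma N)$ uniform auxiliary clauses, and Poisson$(s\gamma n)$ auxiliary clauses inside each position. Call the partition function $Z_s$. The uniform law on all variables is the average of the uniform laws on the windows, and each of these is an average of uniform laws on single positions. Splitting twice gives
\begin{equation}
L\,\phi_n(\gamma)\le\E\log Z_s\le\phi_{nL}(\gamma).
\label{eq:sandwich}
\end{equation}
For fixed $\gamma$, the two bounds differ by $o(N)$.

\paragraph{Proof of Theorem \ref{thm:static}.}
Take $\gamma=0$. By \eqref{eq:sandwich}, $\frac1N\E\log Z$ has the same limit in both ensembles, for every $\beta$. Since $0\le\log Z+\beta\min\Ham\le N\log q$, letting $\beta\to\infty$ shows that $\frac1N\E\min\Ham$ also has a common limit. One clause changes $\min\Ham$ by at most one, so the Poisson Poincar\'e inequality bounds its variance by $\alpha N$. \qed

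\paragraph{Proof of Lemma \ref{lem:flat}.}
For $\gamma>0$, \eqref{eq:deriv} gives
\[
-\frac d{ds}\E\log Z_s=\gamma N\sum_{\ell\ge1}\frac{\zeta^\ell}\ell\,\frac1L\sum_x\E\big\langle\|R_x-\bar R\|_2^2\big\rangle.
\]
By \eqref{eq:sandwich}, the integral of this expression over $s\in[0,1]$ is $o(N)$. So for each fixed $\gamma$ there are values $s_n$ along which the series tends to zero. A diagonal argument lets us also take $\gamma=\gamma_n\to0$. All terms of the series are nonnegative, so each of them tends to zero. \qed

\end{document}
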